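\documentclass[a4paper,10pt,twoside,notitlepage]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\U}{\mathcal U}
\newcommand{\Pos}{\mathcal P}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title[Weak--strong uniqueness for diffusion equations]{The Calder\'on problem for local and nonlocal diffusion equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth anisotropic medium without closed geodesics is determined by diffusion measurements among all bounded measurable media, up to a change of variables. For nonlocal diffusion we use partial exterior data and allow measurable dependence on time. For the heat equation we use the lateral Dirichlet-to-Neumann map and time-independent coefficients. Both results follow from a rigidity theorem in which the unknown medium is an arbitrary symmetric Markov semigroup, so that it may be degenerate, singular or nonlocal. In this class every perfect cloak is a transformation cloak. No unique continuation property of the unknown medium is needed. It is replaced by a \emph{convexity principle}: the set on which the operator intertwining two media preserves positivity is geodesically convex. The results hold in every dimension $n\geq2$.

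\medskip
\noindent{\bf Keywords.} Calder\'on problem, nonlocal diffusion, measurable conductivity, Markov semigroup, cloaking, Titchmarsh convolution theorem.

\noindent{\bf Mathematics Subject Classification (2020)}: Primary 35R30; secondary 35R11, 47D07, 53C22
\end{abstract}

\tableofcontents

\section{Introduction}

Calder\'on's problem \cite{Cal06} is to recover the coefficient of
\[
\Div(\gamma\nabla u)=0\quad\text{in }\Omega
\]
from the Dirichlet-to-Neumann map (DN map). It was posed for bounded measurable $\gamma$, and in the plane it has been solved in that generality \cite{AP06,ALP05}. For $n\geq3$ uniqueness is known for smooth and for Lipschitz scalar conductivities \cite{SU87,CR16}. Recent preprints establish it for smooth anisotropic conductivities \cite{OAI26a} and disprove it for bounded measurable scalar ones in $\R^3$ \cite{OAI26b}. The heat equation supplies data at all frequencies, and has been treated in \cite{BK92,CK01,KKL01,Fei22}; see also \cite{HL26} for nonsmooth spaces with Ricci curvature bounds. These results assume regularity of \emph{both} media being compared. The boundary control method, in particular, uses unique continuation in each of them, and unique continuation fails for measurable coefficients when $n\geq3$ \cite{Mil74}.

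The nonlocal theory began with \cite{GSU20}. Lin, Railo and Zimmermann \cite{LRZ22} determined a time-dependent scalar coefficient in the diffusion equation with jump kernel $\gamma^{1/2}(x,t)\gamma^{1/2}(y,t)|x-y|^{-n-2s}$. Uhlmann and Zimmermann \cite{UZ26} have treated the stationary version of that model for bounded measurable $\gamma$. The product form of the kernel reduces these problems to unique continuation for $(-\Delta)^s$. There is no such reduction for the operator $(-\Div\gamma\nabla)^s$, which also accommodates anisotropy. For this operator, uniqueness is known when both coefficients are smooth \cite{FGKU21,FGK+25}, and further cases follow by reduction to the local problem \cite{GU21,CGRU23}. In this article we remove all regularity assumptions from one of the two media, for both local and nonlocal diffusion.

\subsection{Mathematical modeling and main results}

Throughout, $n\geq2$, $0<T<\infty$, and $\Omega\subset\R^n$ is a bounded Lipschitz open set. We write $\Omega_e=\R^n\setminus\overline\Omega$ and $A_T=A\times(0,T)$. A \emph{conductivity} is a measurable function $\gamma$, with values in the real symmetric matrices, such that $\kappa I\leq\gamma\leq\kappa^{-1}I$ for some $\kappa>0$. It is \emph{isotropic} if its values are multiples of $I$. For a bi-Lipschitz map $\Psi$ of $\R^n$, set
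\[
\Psi^*\gamma=|\det D\Psi|\,(D\Psi)^{-1}(\gamma\circ\Psi)(D\Psi)^{-\top},\qquad \Psi^*\rho=|\det D\Psi|\,\rho\circ\Psi .
\]

Let $0<s<1$, let $\gamma$ be a conductivity on $\R^n_T$, and let $L_\gamma(t)=-\Div(\gamma(\cdot,t)\nabla)$ in $L^2(\R^n)$. We consider the nonlocal diffusion equation
\begin{equation}\label{eq:nonlocal}
\begin{cases}
\p_tu+L_\gamma(t)^su=0&\text{in }\Omega_T,\\
u=f&\text{in }(\Omega_e)_T,\\
u(\cdot,0)=0&\text{in }\Omega,
\end{cases}
\end{equation}
and its exterior DN map
\[
\langle\Lambda^s_\gamma f,h\rangle=\int_0^T\big\langle L_\gamma(t)^{s/2}u_f,L_\gamma(t)^{s/2}h\big\rangle\,dt,\qquad f,h\in C_c^\infty((\Omega_e)_T).
\]

\begin{question}\label{quest}
Suppose that a bounded measurable medium produces the same diffusion measurements as a smooth one. Do the two media agree up to a change of variables?
\end{question}

When the smooth medium is homogeneous, this asks whether a nonsingular material can be perfectly invisible. To our knowledge even that case has been open for $n\geq3$. Our first theorem gives a positive answer for \eqref{eq:nonlocal}.

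\begin{theorem}[Global uniqueness for nonlocal diffusion]\label{thm:nonlocal}
Assume that $\Omega_e$ is connected, and let $W_1,W_2\subset\Omega_e$ be nonempty open sets. Let $\gamma_1,\gamma_2$ be conductivities on $\R^n_T$ equal to $I$ in $(\Omega_e)_T$. Suppose that, for a.e.\ $t$, the matrix $\gamma_2(\cdot,t)$ is smooth on $\R^n$ and the metric $\gamma_2(\cdot,t)^{-1}$ has no closed geodesic. If
\begin{equation}\label{eq:sameDN}
\Lambda^s_{\gamma_1}f|_{(W_2)_T}=\Lambda^s_{\gamma_2}f|_{(W_2)_T}\quad\text{for all }f\in C_c^\infty((W_1)_T),
\end{equation}
then for a.e.\ $t$ there is a volume-preserving bi-Lipschitz map $\Psi_t$ of $\R^n$, equal to the identity in $\Omega_e$, with $\gamma_1(\cdot,t)=\Psi_t^*\gamma_2(\cdot,t)$. If both conductivities are isotropic, then $\gamma_1=\gamma_2$ a.e.\ in $\R^n_T$.
\end{theorem}

We turn to $s=1$ and time-independent coefficients. A \emph{medium} is a pair $(\rho,\gamma)$, where $\gamma$ is a conductivity and the heat capacity $\rho$ is measurable and bounded between two positive constants. A \emph{jump kernel} is a symmetric measurable function $J$ on $\Omega\times\Omega$ with $0\leq J(x,y)\leq C|x-y|^{-n-2\sigma}$ for some $\sigma\in(0,1)$. This includes the time-independent kernels of \cite{LRZ22}, restricted to $\Omega$. We denote by $\Lambda_{\rho,\gamma,J}$ the DN map on $(\p\Omega)_T$ of
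\begin{equation}\label{eq:local}
\rho\,\p_tu-\Div(\gamma\nabla u)+\mathrm{p.v.}\!\int_\Omega J(x,y)\big(u(x,t)-u(y,t)\big)\,dy=0\quad\text{in }\Omega_T
\end{equation}
with zero initial value. Its definition is given in Section \ref{sec:forward}.

\begin{definition}\label{def:ref}
A \emph{smooth medium} is a medium $(\rho_0,\gamma_0)$ which is $C^\infty$ on $\R^n$ and equals $(1,I)$ outside a compact set. Its metric and generator are
\[
g=\rho_0\gamma_0^{-1},\qquad L_0=-\rho_0^{-1}\Div(\gamma_0\nabla).
\]
It is \emph{admissible} if $\overline\Omega$ lies in the interior of a set $D$, diffeomorphic to a closed ball, such that $\p D$ is strictly convex for $g$ and $D$ contains no closed geodesic of $g$.
\end{definition}

If $g$ has no closed geodesic in $\R^n$, one can take for $D$ a large Euclidean ball. Thus all nontrapping media are admissible, whether or not they have conjugate points. If $\overline\Omega$ is itself diffeomorphic to a ball, with strictly convex boundary and no closed geodesic, one can take a slight enlargement of $\overline\Omega$. This covers all simple metrics.

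\begin{theorem}[Global uniqueness from boundary data]\label{thm:local}
Let $(\rho_0,\gamma_0)$ be admissible, let $(\rho,\gamma)$ be any medium on $\Omega$, and let $J$ be a jump kernel. Then $\Lambda_{\rho,\gamma,J}=\Lambda_{\rho_0,\gamma_0,0}$ if and only if $J=0$ a.e.\ and
\[
(\rho,\gamma)=(\Psi^*\rho_0,\Psi^*\gamma_0)\quad\text{a.e.\ in }\Omega
\]
for a bi-Lipschitz map $\Psi$ of $\R^n$ equal to the identity in $\Omega_e$. If in addition $\gamma$ and $\gamma_0$ are isotropic, then $\rho=\rho_0$ and $\gamma=\gamma_0$ a.e.\ in $\Omega$.
\end{theorem}

Both theorems follow from a statement in which $\overline\Omega$ is replaced by an arbitrary finite measure space. By a \emph{symmetric Markov semigroup} we mean a strongly continuous semigroup of self-adjoint contractions $P_t$ on an $L^2$ space such that $P_tf\geq0$ for $f\geq0$ and $P_t1=1$. The last identity refers to the monotone extension of $P_t$ to nonnegative functions.

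\begin{theorem}[Rigidity among Markov semigroups]\label{thm:markov}
Let $(\rho_0,\gamma_0)$ be admissible. Let $X=\Omega_e\sqcup Y$ carry a measure $m$ with $m=\rho_0\,dx$ on $\Omega_e$ and $m(Y)<\infty$. Let $P_t$ be a symmetric Markov semigroup on $L^2(X,m)$ such that
\begin{equation}\label{eq:samesemi}
P_tf=e^{-tL_0}f\quad\text{in }\Omega_e\qquad\text{for all }f\in L^2(\Omega_e),\ 0<t<T.
\end{equation}
Then there are a set $Y_0\subset Y$ with $P_t1_{Y_0}=1_{Y_0}$ and a measurable map $\Psi\colon X\setminus Y_0\to\R^n$ with the following properties. It is the identity on $\Omega_e$, it maps $Y\setminus Y_0$ into $\overline\Omega$, it pushes $m$ forward to $\rho_0\,dx$, and
\begin{equation}\label{eq:factor}
P_t(f\circ\Psi)=(e^{-tL_0}f)\circ\Psi\qquad\text{for all }f\in L^2(\R^n),\ t>0.
\end{equation}
Here $f\circ\Psi$ is extended by zero to $Y_0$.
\end{theorem}

The set $Y_0$ is a hidden region which exchanges no heat with the rest of $X$. The cloaks of transformation optics \cite{GLU03,GKLU07} are built from such a region and a singular change of variables. Theorem \ref{thm:markov} is a converse: a medium of this class which is perfectly invisible to diffusion must come from a point transformation. By Theorem \ref{thm:local}, a uniformly elliptic medium has no hidden region.

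We do not know whether the absence of closed geodesics is necessary. We also make no claim about two nonsmooth media, or about time-dependent coefficients when $s=1$.

\medskip
\noindent\textbf{Ideas of the proof.}
As in the boundary control method, equal data give an isometry $\U$ which intertwines the two semigroups. The problem is to show that $\U$ preserves positivity. Once this is known, $\U$ is a weighted composition operator, as in \cite{Lam58}. Positive intertwining operators were studied in \cite{Are02,ABE12}, where their existence is the hypothesis.

Let $\Pos$ be the open set on which $\U$ preserves positivity. If $U$ and $U'$ are the resolvents of two nonnegative sources in $\Pos$, computed in the unknown medium, then $\int|UU'|=\int UU'$. The right side is known, and it is exponentially small at high frequency. Titchmarsh's convolution theorem, applied at almost every point of $X$, turns this into a pointwise statement: the two waves cannot both arrive there early. Combining it with Tataru's theorem \emph{in the smooth medium only}, we show that $\Pos$ contains every minimizing geodesic between two of its points. Finally, if such a set contains $\p D$ and misses a point of $D$, then Birkhoff's curve shortening produces a closed geodesic.

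\subsection{Organization of the article}
Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:forward} we define the forward problems and pass from the DN maps to semigroups. The convexity principle is proved in Section \ref{sec:convex}, and Theorem \ref{thm:markov} in Section \ref{sec:reduction}. Section \ref{sec:global} contains the proofs of Theorems \ref{thm:nonlocal} and \ref{thm:local}. Appendix \ref{sec:app} shows that the analogue of Theorem \ref{thm:markov} is false when $L_0$ is replaced by the fractional Laplacian.

\section{Preliminaries}\label{sec:prelim}

Functions are real-valued, and $L^2(A)$ is regarded as a subspace of the ambient $L^2$ space by extension by zero. For a smooth medium we use the measure $\mu_0=\rho_0\,dx$ and the distance $d$ of $g$. We write $B(A,r)=\{x:d(x,A)<r\}$.

\subsection{Heat kernel estimates}
For a medium $(\rho,\gamma)$ on $\R^n$, the semigroup generated by $\rho^{-1}\Div(\gamma\nabla)$ has a continuous kernel $p_t$ with respect to $\rho\,dx$. It satisfies Aronson's estimates \cite{Aro67,SC92}
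\begin{equation}\label{eq:aronson}
c\,t^{-n/2}e^{-C|x-y|^2/t}\leq p_t(x,y)\leq C\,t^{-n/2}e^{-c|x-y|^2/t}.
\end{equation}
For a smooth medium we have Varadhan's formula \cite{Var67,Nor97}
\begin{equation}\label{eq:varadhan}
\lim_{t\to0}4t\log p_t(x,y)=-d(x,y)^2\quad\text{locally uniformly},
\end{equation}
and the Davies--Gaffney estimate \cite{Dav92}
\begin{equation}\label{eq:davies}
\|e^{-tL_0}f\|_{L^2(F)}\leq e^{-d(O,F)^2/4t}\|f\|,\qquad f\in L^2(O).
\end{equation}

\subsection{Waves in a smooth medium}
Let $S(\sigma)=\sin(\sigma\sqrt{L_0})/\sqrt{L_0}$. Then $\|S(\sigma)\|\leq\sigma$ for $\sigma\geq0$, and
\[
\int_0^\infty e^{-\tau\sigma}S(\sigma)\,d\sigma=(L_0+\tau^2)^{-1},\qquad\tau>0.
\]
By finite speed of propagation, $S(\sigma)$ maps $L^2(O)$ to functions supported within distance $\sigma$ of $O$. Tataru's unique continuation theorem \cite{Tat95}, in the global form given in \cite{KKL01,HLOS18}, implies the following: if $h\in L^2(\R^n)$ and $S(\sigma)h=0$ in an open set $O$ for $|\sigma|<r$, then $h=0$ in $B(O,r)$. We use the dual statement.

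\begin{proposition}[Approximate controllability]\label{prop:tataru}
For every nonempty open set $O$ and every $r>0$, the closed span of $\{S(\sigma)h:h\in L^2(O),\ 0<\sigma<r\}$ contains $L^2(B(O,r))$.
\end{proposition}

\subsection{Laplace transforms and convolutions}
The following facts are classical; see \cite{Tit26} and \cite[Section VI.5]{Yos80}.

\begin{proposition}\label{prop:titch}
Let $\ell>0$.
\begin{enumerate}
\item[(i)] If $c$ is continuous and polynomially bounded on $[0,\infty)$, and $\int_0^\infty e^{-\tau\sigma}c(\sigma)\,d\sigma=O(e^{-\tau\ell})$ as $\tau\to+\infty$, then $c=0$ on $[0,\ell]$.
\item[(ii)] If $w,w'\in L^1(0,\ell)$ and $w*w'=0$ a.e.\ in $(0,\ell)$, then there are $\ell_1,\ell_2\in[0,\ell]$ with $\ell_1+\ell_2\geq\ell$ such that $w=0$ a.e.\ in $(0,\ell_1)$ and $w'=0$ a.e.\ in $(0,\ell_2)$.
\end{enumerate}
\end{proposition}

\subsection{Discrete open maps}
We need the theorem of Chernavskii and V\"ais\"al\"a \cite{Vai66}; see also \cite[Section I.4]{Ric93}.

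\begin{proposition}\label{prop:vaisala}
If a continuous open map $\Psi\colon\R^n\to\R^n$ has discrete fibers, then its local index is either positive at every point or negative at every point.
\end{proposition}

\section{The forward problems}\label{sec:forward}

\subsection{Nonlocal diffusion}
Put $B_t(u,v)=\langle L_\gamma(t)^{s/2}u,L_\gamma(t)^{s/2}v\rangle$. Operator monotonicity of $\lambda\mapsto\lambda^s$ gives
\[
\kappa^s\|(-\Delta)^{s/2}u\|^2\leq B_t(u,u)\leq\kappa^{-s}\|(-\Delta)^{s/2}u\|^2 .
\]
The form is measurable in $t$, since it is an integral of resolvents and these depend strongly continuously on $\gamma$ under local convergence in measure. Let $\widetilde H^s(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\R^n)$. By Lions' theorem \cite[Chapter XVIII]{DL92}, problem \eqref{eq:nonlocal} has a unique weak solution with $u_f-f\in L^2(0,T;\widetilde H^s(\Omega))$.

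The second step of the next proof is the moment argument of \cite{FGKU21}.

\begin{lemma}\label{lem:freeze}
Under the assumptions of Theorem \ref{thm:nonlocal}, for a.e.\ $t$ we have
\[
e^{-rL_{\gamma_1}(t)}\varphi=e^{-rL_{\gamma_2}(t)}\varphi\quad\text{in }\Omega_e\qquad\text{for all }\varphi\in L^2(\Omega_e),\ r>0.
\]
\end{lemma}

\begin{proof}
Shrinking the sets, we may assume that $W_1$ and $W_2$ are balls with disjoint closures. Let $\varphi\in C_c^\infty(W_1)$ and $\psi\in C_c^\infty(W_2)$.

\emph{Step 1. Freezing time.} Let $\gamma$ be either conductivity. Since $L_\gamma(t)\varphi=-\Delta\varphi$, the norm of $L_\gamma(t)^s\varphi$ in $L^2$ is bounded uniformly in $t$. The same holds for $\psi$. For $\beta\in C_c^\infty((0,T))$ the function $w=u_{\beta\varphi}-\beta\varphi$ solves
\[
\p_tw+L_\gamma(t)^sw=-\beta L_\gamma(t)^s\varphi\quad\text{in }\Omega_T,
\]
and the energy identity gives $\|w(t)\|_{L^2}\leq C\|\beta\|_{L^1}$. Therefore
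\[
\langle\Lambda^s_\gamma(\beta\varphi),\beta\psi\rangle=\int_0^T\beta(t)^2B_t(\varphi,\psi)\,dt+O(\|\beta\|_{L^1}^2).
\]
Take $\beta(t)=\delta^{-1/2}\beta_0((t-t_0)/\delta)$ with $\|\beta_0\|_{L^2}=1$. As $\delta\to0$, the right side tends to $B_{t_0}(\varphi,\psi)$ at every Lebesgue point $t_0$. Using countable $H^s$-dense families of test functions, we deduce from \eqref{eq:sameDN} that, for a.e.\ $t$, the operators $L_j=L_{\gamma_j}(t)$ satisfy
\begin{equation}\label{eq:frozen}
\langle L_1^s\varphi,\psi\rangle=\langle L_2^s\varphi,\psi\rangle\quad\text{for all }\varphi\in C_c^\infty(W_1),\ \psi\in C_c^\infty(W_2).
\end{equation}

\emph{Step 2. Moments.} Fix such a $t$ and set $F(r)=\langle(e^{-rL_1}-e^{-rL_2})\varphi,\psi\rangle$. Since $L_j^k\varphi=(-\Delta)^k\varphi$, every derivative of $F$ is bounded, and it is $O(e^{-c/r})$ as $r\to0$ by \eqref{eq:aronson}. Apply \eqref{eq:frozen} to $(-\Delta)^k\varphi$ and use the formula
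\[
L^s=\frac1{\Gamma(-s)}\int_0^\infty(e^{-rL}-1)\,r^{-1-s}\,dr.
\]
After $k$ integrations by parts we obtain $\int_0^\infty F(r)r^{-1-s-k}\,dr=0$ for all $k\geq0$. Thus $G(y)=F(1/y)y^{s-1}$ is integrable on $(0,\infty)$, decays exponentially, and has vanishing moments. Its Fourier transform is analytic and flat at the origin, so $F=0$.

\emph{Step 3. Continuation in the exterior.} For $\lambda>0$ let $R=(L_1+\lambda)^{-1}-(L_2+\lambda)^{-1}$. For every $\phi\in L^2(\R^n)$, the function $R\phi$ solves $(-\Delta+\lambda)R\phi=0$ in the connected set $\Omega_e$, and is therefore analytic there. By Step 2, $R\varphi$ vanishes in $W_2$, hence in $\Omega_e$. Since $R$ is symmetric, for $\phi\in L^2(\Omega_e)$ the function $R\phi$ vanishes in $W_1$, hence in $\Omega_e$. Uniqueness for the Laplace transform finishes the proof.
\end{proof}

\subsection{The heat equation with jumps}
For $u,v\in H^1(\Omega)$ let
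\[
\E_\Omega(u,v)=\int_\Omega\gamma\nabla u\cdot\nabla v\,dx+\frac12\iint_{\Omega\times\Omega}J(x,y)(u(x)-u(y))(v(x)-v(y))\,dx\,dy .
\]
This form is bounded because $H^1(\Omega)\subset H^\sigma(\Omega)$. Let $f,h\in C^\infty(\R^n\times[0,T])$, with $f(\cdot,0)=h(\cdot,T)=0$ in $\Omega$. Lions' theorem gives a unique weak solution $u_f$ of \eqref{eq:local} with zero initial value and $u_f-f\in L^2(0,T;H_0^1(\Omega))$. We define
\[
\langle\Lambda_{\rho,\gamma,J}f,h\rangle=\int_0^T\Big(\E_\Omega(u_f,h)-\int_\Omega\rho\,u_f\,\p_th\,dx\Big)dt .
\]
This depends only on the values of $f$ and $h$ on $(\p\Omega)_T$.

Extend $(\rho,\gamma)$ to $\Omega_e$ by a smooth medium $(\rho_0,\gamma_0)$. The form
\[
\E(u,v)=\E_\Omega(u,v)+\int_{\Omega_e}\gamma_0\nabla u\cdot\nabla v\,dx,\qquad u,v\in H^1(\R^n),
\]
is a Dirichlet form on $L^2(\rho\,dx)$. Let $L$ be its generator. For $\chi_j=\chi(\cdot/j)$, where $\chi\in C_c^\infty(\R^n)$ equals $1$ near $0$, we have $L\chi_j=-\Delta\chi_j$ when $j$ is large. Hence $|e^{-tL}\chi_j-\chi_j|\leq Ct/j^2$, and $e^{-tL}$ is a symmetric Markov semigroup.

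\begin{lemma}\label{lem:glue}
If $\Lambda_{\rho,\gamma,J}=\Lambda_{\rho_0,\gamma_0,0}$, then $P_t=e^{-tL}$ satisfies \eqref{eq:samesemi}.
\end{lemma}

\begin{proof}
For $\varphi\in C_c^\infty(\Omega_e)$ let $f(t)=e^{-tL_0}\varphi$. Define $u=u_f$ in $\Omega_T$ and $u=f$ in $(\Omega_e)_T$, so that $u\in L^2(0,T;H^1(\R^n))$. In the weak formulation of $\p_tu+Lu=0$, tested with $h\in C_c^\infty(\R^n\times[0,T))$, the contribution of $\Omega$ is $\langle\Lambda_{\rho,\gamma,J}f,h\rangle$. By hypothesis this equals the contribution of $\Omega$ in the weak formulation of $\p_tf+L_0f=0$. The exterior contributions coincide as well. Hence $u(t)=e^{-tL}\varphi$, and the claim follows by density.
\end{proof}

\section{The convexity principle}\label{sec:convex}

In this section $(\rho_0,\gamma_0)$ is any smooth medium, with no condition on its geodesics, and $W\subset\R^n$ is any nonempty open set. Let $(X,m)$ be a $\sigma$-finite measure space containing $(W,\mu_0)$. Let $L\geq0$ be a self-adjoint operator on $L^2(X)$ such that $P_t=e^{-tL}$ preserves positivity and
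\begin{equation}\label{eq:dataW}
\langle P_tf,f'\rangle=\langle e^{-tL_0}f,f'\rangle\qquad\text{for all }f,f'\in L^2(W),\ 0<t<T.
\end{equation}
Both sides are analytic in $t$, so the identity holds for all $t\geq0$.

\subsection{The intertwining operator}

\begin{lemma}\label{lem:U}
There is a linear isometry $\U\colon L^2(\R^n,\mu_0)\to L^2(X)$ such that $\U f=f$ for $f\in L^2(W)$ and $\U e^{-tL_0}=P_t\,\U$. Its range is the closed span of $\{P_tf:f\in L^2(W),\ t\geq0\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:dataW} and self-adjointness, the rule
\[
\sum_je^{-t_jL_0}f_j\longmapsto\sum_jP_{t_j}f_j,\qquad f_j\in L^2(W),\ t_j\geq0,
\]
preserves inner products, and is therefore well defined. The closure of its domain contains $L^2(W)$ and reduces $L_0$, so it is invariant under every $S(\sigma)$. By Proposition \ref{prop:tataru} it is all of $L^2(\R^n)$.
\end{proof}

Let $\Pos$ be the union of all open sets $O\subset\R^n$ such that $\U f\geq0$ whenever $0\leq f\in L^2(O)$. Then $W\subset\Pos$. Splitting a function into countably many pieces shows that $\U f\geq0$ whenever $0\leq f\in L^2(\Pos)$.

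\begin{theorem}[Convexity principle]\label{thm:convex}
Every minimizing geodesic of $g$ with both endpoints in $\Pos$ is contained in $\Pos$.
\end{theorem}

\subsection{Disjointness of supports}
For measurable sets $A,A'\subset\R^n$ we write $A\perp A'$ if
\[
(\U f)(\U f')=0\quad\text{a.e.\ in }X\qquad\text{for all }f\in L^2(A),\ f'\in L^2(A').
\]
The product is a continuous bilinear map into $L^1(X)$. Hence this symmetric relation passes to subsets and to countable unions in each argument. For points, we write $y\perp y'$ if they have neighborhoods $A,A'$ with $A\perp A'$. If $K,K'$ are compact and $y\perp y'$ for all $(y,y')\in K\times K'$, then a finite covering argument gives neighborhoods $A,A'$ of $K,K'$ with $A\perp A'$.

\begin{proposition}\label{prop:disjoint}
Let $O,O'\subset\Pos$ be nonempty open sets, and let $r,r'>0$ satisfy $r+r'\leq d(O,O')$. Then $B(O,r)\perp B(O',r')$.
\end{proposition}

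\begin{proof}
Let $\ell=d(O,O')$, and take nonnegative functions $h\in L^2(O)$ and $h'\in L^2(O')$. Define
\[
w(\sigma)=\U S(\sigma)h,\qquad w'(\sigma)=\U S(\sigma)h',\qquad c(\sigma)=\int_0^\sigma w(\theta)\,w'(\sigma-\theta)\,d\theta .
\]
The functions $w,w'$ are continuous with values in $L^2(X)$. The function $c$ is continuous with values in $L^1(X)$, and $\|c(\sigma)\|_{L^1}\leq C\sigma^3$. Since $\U$ is an isometry, finite speed of propagation for $L_0$ gives
\begin{equation}\label{eq:mean}
\int_Xc(\sigma)\,dm=\int_0^\sigma\langle S(\theta)h,S(\sigma-\theta)h'\rangle\,d\theta=0\qquad\text{for }0\leq\sigma<\ell .
\end{equation}

We use positivity to remove the integral over $X$. For $\tau>0$ the Laplace transform of $w$ is
\[
\widehat w(\tau)=\U(L_0+\tau^2)^{-1}h=\int_0^\infty e^{-\tau^2t}P_t\,\U h\,dt .
\]
It is nonnegative because $O\subset\Pos$, and the same is true of $\widehat{w'}(\tau)$. Thus $\widehat c(\tau)=\widehat w(\tau)\widehat{w'}(\tau)\geq0$. By \eqref{eq:mean},
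\[
\|\widehat c(\tau)\|_{L^1(X)}=\int_\ell^\infty e^{-\tau\sigma}\Big(\int_Xc(\sigma)\,dm\Big)d\sigma\leq Ce^{-\tau\ell},\qquad\tau\geq1 .
\]
Apply Proposition \ref{prop:titch}(i) to $\int_Xc(\sigma)\phi\,dm$ for every $\phi\in L^\infty(X)$. We find that $c(\sigma)=0$ in $L^1(X)$ for $0\leq\sigma\leq\ell$.

Choose jointly measurable representatives of $w$ and $w'$. By Fubini's theorem, for a.e.\ $x\in X$ the functions $w(\cdot,x)$ and $w'(\cdot,x)$ belong to $L^2(0,\ell)$, and their convolution vanishes a.e.\ in $(0,\ell)$. Since $r+r'\leq\ell$, Proposition \ref{prop:titch}(ii) shows that either $w(\cdot,x)=0$ a.e.\ in $(0,r)$ or $w'(\cdot,x)=0$ a.e.\ in $(0,r')$. By Fubini's theorem and continuity,
\[
(\U S(\sigma)h)\,(\U S(\sigma')h')=0\quad\text{in }L^1(X)\qquad\text{for all }0<\sigma<r,\ 0<\sigma'<r'.
\]
Bilinearity removes the sign condition on $h$ and $h'$. Proposition \ref{prop:tataru} now gives the result.
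\end{proof}

\begin{lemma}\label{lem:criterion}
Let $y$ lie on a minimizing geodesic with endpoints $z_-,z_+\in\Pos$. If $d(y',z_+)<d(y,z_+)$, then $y\perp y'$.
\end{lemma}

\begin{proof}
For small $\varepsilon>0$ the balls $O=B(z_-,\varepsilon)$ and $O'=B(z_+,\varepsilon)$ lie in $\Pos$, and
\[
d(z_-,y)+d(y',z_+)+4\varepsilon\leq d(z_-,z_+).
\]
Apply Proposition \ref{prop:disjoint} with $r=d(z_-,y)+\varepsilon$ and $r'=d(y',z_+)+\varepsilon$.
\end{proof}

\subsection{Propagation of positivity}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $y=\zeta(0)$ be an interior point of a unit speed minimizing geodesic $\zeta$ with endpoints in $\Pos$. Since $\Pos$ is open, there are $a,b>0$ such that $\zeta(-a),\zeta(b)\in\Pos$ and $\zeta$ is minimizing on a neighborhood of $[-a,b]$.

\emph{Step 1. $\U$ preserves disjointness near $y$.} The distance to the cut point is continuous on the unit tangent bundle. Hence $(y,\dot\zeta(0))$ has a neighborhood $\mathcal V$ with the following properties. For $(y_1,v)\in\mathcal V$, the geodesic $\sigma\mapsto\exp_{y_1}(\sigma v)$ is minimizing on $[-a,b]$, and its endpoints $z_-,z_+$ lie in $\Pos$. Moreover, the functions $d(\cdot,z_\pm)$ are smooth in a fixed neighborhood of $y$, with uniformly bounded Hessians, and their gradients at $y_1$ are $\mp v$.

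For $y_1$ near $y$, the fiber of $\mathcal V$ over $y_1$ contains a spherical cap of fixed size. Hence there is $c>0$ such that, for every unit vector $\xi$ at $y_1$, some $v$ in this fiber has $|\langle\xi,v\rangle_g|\geq c$. Let $y_2=\exp_{y_1}(\varepsilon\xi)$. If $\langle\xi,v\rangle_g\geq c$, then
\[
d(y_2,z_+)\leq d(y_1,z_+)-c\varepsilon+C\varepsilon^2 .
\]
If $\langle\xi,v\rangle_g\leq-c$, the same holds with $z_-$ in place of $z_+$. By Lemma \ref{lem:criterion}, $y_1\perp y_2$ whenever $0<\varepsilon<c/C$.

Thus $y$ has a bounded open neighborhood $N$ in which any two distinct points satisfy $y_1\perp y_2$. It follows that $K\perp K'$ for disjoint compact subsets of $N$. By inner regularity,
\begin{equation}\label{eq:localdisj}
A\perp A'\qquad\text{for all disjoint measurable sets }A,A'\subset N .
\end{equation}

\emph{Step 2. Choice of a source.} Fix $0<b'<b$ such that $z=\zeta(b')\in\Pos$. We claim that
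\[
\overline{B(z,b')}\setminus\{y\}\subset B(\zeta(b),b).
\]
Indeed, if $d(y',z)\leq b'$, then $d(y',\zeta(b))\leq b$. Equality forces a minimizing geodesic of length $b'$ from $y'$ to $z$ to continue along $\zeta$ without a corner, which gives $y'=y$.

By compactness, for small $\delta>0$ the set $K=\overline{B(z,b'+4\delta)}\setminus N$ is contained in $B(\zeta(b),b)$. Lemma \ref{lem:criterion} gives $y\perp y'$ for all $y'\in K$. We can therefore choose $0<\varepsilon\leq\delta$ such that the balls $B=B(y,\varepsilon)$ and $O=B(z,\varepsilon)$ satisfy
\[
B\subset N,\qquad B\perp K,\qquad O\subset\Pos .
\]
Put $F=\R^n\setminus(N\cup K)$ and $u_t=e^{-tL_0}1_O$. Points of $B$ and $O$ are at distance at most $b'+2\delta$, whereas $d(O,F)\geq b'+3\delta$. By \eqref{eq:varadhan} and \eqref{eq:davies},
\begin{equation}\label{eq:ratio}
\frac{\|u_t\|_{L^2(F)}}{\inf_Bu_t}\longrightarrow0\qquad\text{as }t\to0 .
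\end{equation}

\emph{Step 3. The sign.} Let $\alpha=\U1_B$ and $X_-=\{\alpha<0\}$. For measurable $A\subset B$, the functions $\U1_A$ and $\U1_{B\setminus A}$ have sum $\alpha$, and their product is zero by \eqref{eq:localdisj}. Hence
\begin{equation}\label{eq:indicator}
\U1_A=\alpha\,1_{X_A}\qquad\text{for some measurable }X_A\subset X .
\end{equation}
In particular $\U1_A\leq0$ on $X_-$. By approximation, $\U f\leq0$ on $X_-$ whenever $0\leq f\in L^2(B)$. Applying this to $f=1_B(u_t-\inf_Bu_t)$, we get
\[
\U(1_Bu_t)\leq\alpha\,\inf\nolimits_Bu_t\qquad\text{on }X_- .
\]
The images under $\U$ of $1_{N\setminus B}u_t$ and $1_Ku_t$ vanish on $X_-$, because $B\perp N\setminus B$ and $B\perp K$. Since $O\subset\Pos$, we conclude that
\[
0\leq P_t\,\U1_O=\U u_t\leq\alpha\,\inf\nolimits_Bu_t+\U(1_Fu_t)\qquad\text{on }X_- .
\]
Thus $\|\alpha\|_{L^2(X_-)}\inf_Bu_t\leq\|u_t\|_{L^2(F)}$, and \eqref{eq:ratio} shows that $\alpha\geq0$ a.e. By \eqref{eq:indicator}, $\U$ preserves positivity on $L^2(B)$. Hence $y\in\Pos$.
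\end{proof}

\section{Reduction to a change of variables}\label{sec:reduction}

\subsection{Convex sets and closed geodesics}
The next lemma adapts the proof of the Lusternik--Fet theorem by Birkhoff's curve shortening; compare \cite{Kli78}.

\begin{lemma}\label{lem:birkhoff}
Let $D$ be as in Definition \ref{def:ref}. Suppose that a set $\Pos\subset\R^n$ contains $\p D$ and every minimizing geodesic between two of its own points. Then $D\subset\Pos$.
\end{lemma}

\begin{proof}
Since $\p D$ is strictly convex, there is $r_0>0$ such that any two points of $D$ at distance at most $r_0$ are joined by a unique minimizing geodesic, which lies in $D$ and depends continuously on its endpoints. We call these geodesics \emph{short}. A short geodesic with endpoints in $Q=\Pos\cap D$ lies in $Q$. We show that the inclusion $\p D\to Q$ is null-homotopic. This proves the lemma, because $\p D$ is not null-homotopic in $\R^n\setminus\{p\}$ for any interior point $p$ of $D$.

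Let $\Pi$ be the compact set of cyclic sequences $x=(x_1,\dots,x_k)$ in $D$ with $\ell_i=d(x_i,x_{i+1})\leq r_0$. We identify $x$ with the closed polygon formed by the short geodesics. Put $E(x)=\sum\ell_i^2$.

Move each vertex $x_i$ toward $x_{i+1}$ by the fraction $\theta\in[0,1/2]$ of its side. The new sides have length at most $(1-\theta)\ell_i+\theta\ell_{i+1}$. This defines a homotopy in $\Pi$ from the identity to the midpoint map $\Phi$. It fixes constant polygons and preserves the class of polygons contained in $Q$. Moreover,
\[
E(\Phi x)\leq\sum_i\Big(\frac{\ell_i+\ell_{i+1}}2\Big)^2\leq E(x).
\]
Equality throughout requires equal sides and, unless $x$ is constant, no corners. Since $D$ contains no closed geodesic, equality holds only for constant polygons. Every limit point $x^*$ of an orbit $(\Phi^jx)$ satisfies $E(\Phi x^*)=E(x^*)$, so $E(\Phi^jx)$ decreases to $0$. By Dini's theorem the convergence is uniform on $\Pi$.

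Identify $\p D$ with the unit sphere of $\R^{n-2}\times\mathbb C$, and sweep it out by the loops
\[
\phi\longmapsto\big(\eta,\sqrt{1-|\eta|^2}\,e^{i\phi}\big),\qquad\eta\in\R^{n-2},\ |\eta|\leq1 .
\]
When $n=2$ there is a single loop. Every continuous family of loops with this parameter set, constant for $|\eta|=1$, defines a map of the sphere.

For $k$ large, short geodesics deform these loops within $Q$ into inscribed polygons in $\Pi$. Next apply the above homotopy repeatedly, until every polygon in the family has length at most $r_0$. Finally contract each polygon to its first vertex along short geodesics. All these deformations stay in $Q$ and fix constant loops. The resulting map of the sphere factors through the contractible set $\{|\eta|\leq1\}$, so it is null-homotopic in $Q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:markov}}
Apply Section \ref{sec:convex} with $W=\Omega_e$. The set $\Pos$ contains $\Omega_e$, hence also $\p D$. By Theorem \ref{thm:convex} and Lemma \ref{lem:birkhoff}, $\Pos=\R^n$. Thus $\U$ preserves positivity. If $f,f'\geq0$ and $ff'=0$, then $\U f$ and $\U f'$ are nonnegative and orthogonal, so their product is zero.

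\emph{Step 1. The map $\Psi$.} Let $\alpha=\U1_{\overline\Omega}\geq0$. This function is orthogonal to $L^2(\Omega_e)$, so it vanishes outside $Y$. For $f\in L^\infty(\overline\Omega)$ we have $|\U f|\leq\|f\|_\infty\alpha$. Define $Vf=\U f/\alpha$ on $\{\alpha>0\}$. As in \eqref{eq:indicator}, $V$ maps indicators of disjoint sets to indicators of disjoint sets. It is therefore multiplicative on simple functions, and hence on $L^\infty(\overline\Omega)$.

Put $\Psi=(Vx_1,\dots,Vx_n)$. For every polynomial $p$ we have $Vp=p\circ\Psi$, and so $|p\circ\Psi|\leq\sup_{\overline\Omega}|p|$ a.e. Using countably many polynomials, we see that $\Psi$ takes its values in $\overline\Omega$ a.e. By the Weierstrass theorem,
\begin{equation}\label{eq:composition}
\U f=\alpha\cdot(f\circ\Psi)
\end{equation}
for all $f\in C(\overline\Omega)$. Since $\U$ is an isometry, $\Psi$ pushes $\alpha^2m$ forward to $\mu_0|_{\overline\Omega}$, and \eqref{eq:composition} extends to $L^2(\overline\Omega)$. Extend $\Psi$ to $\Omega_e$ as the identity, and put $a=1_{\Omega_e}+\alpha$. Then $\U f=a\cdot(f\circ\Psi)$ for all $f\in L^2(\R^n)$.

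\emph{Step 2. The weight.} Take compactly supported functions $0\leq\chi_j\uparrow1$ in the identity $P_t\,\U\chi_j=\U e^{-tL_0}\chi_j$. Since $e^{-tL_0}1=1$, monotone convergence gives $P_ta=a$. Hence $1-a=1_Y-\alpha$, which belongs to $L^2(X)$, is fixed by $P_t$.

The function $h=|1-a|$ satisfies $P_th\geq h$ and $\|P_th\|\leq\|h\|$, so $P_th=h$. It vanishes on $\Omega_e$, and therefore $\langle h,P_tf\rangle=\langle h,f\rangle=0$ for all $f\in L^2(\Omega_e)$. By Lemma \ref{lem:U}, $h$ is orthogonal to the range of $\U$, and in particular to $\alpha$. Thus $|1-\alpha|\,\alpha=0$ on $Y$. With $Y_0=\{a=0\}$ we have $a=1$ outside $Y_0$ and $1_{Y_0}=h$. All assertions follow.\qed

\section{The global uniqueness}\label{sec:global}

\subsection{Regularity and injectivity of the change of variables}
The map in Theorem \ref{thm:markov} is only measurable and need not be injective. For uniformly elliptic media it is bi-Lipschitz.

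\begin{proposition}\label{prop:bilip}
Let $(\rho_0,\gamma_0)$ be admissible, let $(\rho,\gamma)$ be a medium equal to $(\rho_0,\gamma_0)$ in $\Omega_e$, and let $J$ be a jump kernel. Let $L$ be the generator defined in Section \ref{sec:forward}, and suppose that $P_t=e^{-tL}$ satisfies \eqref{eq:samesemi}. Then $J=0$ a.e., and $(\rho,\gamma)=(\Psi^*\rho_0,\Psi^*\gamma_0)$ for a bi-Lipschitz map $\Psi$ equal to the identity in $\Omega_e$. If $\gamma$ and $\gamma_0$ are isotropic in $\Omega$, then $\Psi$ is the identity.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:markov} with $X=\R^n$ and $m=\rho\,dx$. The function $1_{Y_0}$ lies in the kernel of $L$. It thus belongs to $H^1(\R^n)$ and has zero gradient, so $Y_0$ is a null set. By \eqref{eq:factor}, for every $f\in C_c^\infty(\R^n)$,
\begin{equation}\label{eq:generator}
f\circ\Psi\in\operatorname{Dom}(L)\subset H^1(\R^n),\qquad L(f\circ\Psi)=(L_0f)\circ\Psi .
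\end{equation}

\emph{Step 1. There are no jumps.} Let $f,f'\in C_c^\infty(\R^n)$ be nonnegative with disjoint supports, and put $u=f\circ\Psi$ and $u'=f'\circ\Psi$. Then $uu'=0$, so at almost every point one of $\nabla u$, $\nabla u'$ vanishes. Hence
\[
0=\langle L_0f,f'\rangle=\E(u,u')=-\iint_{\Omega\times\Omega}J(x,y)\,u(x)\,u'(y)\,dx\,dy .
\]
A countable family of such pairs shows that $J=0$ a.e.\ on $\{\Psi(x)\neq\Psi(y)\}$. The complement of this set is null, because $\Psi_*m=\mu_0$ has no atoms.

\emph{Step 2. $\Psi$ is Lipschitz.} Now $L=-\rho^{-1}\Div(\gamma\nabla)$. Apply \eqref{eq:generator} to $f$ and to $f^2$, and use the product rule. For $u=f\circ\Psi$ this gives
\[
\rho^{-1}\gamma\nabla u\cdot\nabla u=(\rho_0^{-1}\gamma_0\nabla f\cdot\nabla f)\circ\Psi .
\]
The map $\Psi$ preserves every Euclidean ball containing $\overline\Omega$. Taking $f$ to be linear on such a ball, we find that $\Psi\in H^1_{\rm loc}$ and
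\begin{equation}\label{eq:metric}
D\Psi\,(\rho^{-1}\gamma)\,(D\Psi)^\top=(\rho_0^{-1}\gamma_0)\circ\Psi\qquad\text{a.e.}
\end{equation}
Thus $D\Psi$ is bounded, and we choose the Lipschitz representative of $\Psi$.

\emph{Step 3. $\Psi$ is open and has finite fibers.} Let $B_\varepsilon(y)$ denote a Euclidean ball, and let $p_t,p^0_t$ be the two heat kernels. By \eqref{eq:factor} and continuity, for all $x$ and $y$,
\[
\int_{\Psi^{-1}(B_\varepsilon(y))}p_t(x,\cdot)\,dm=\int_{B_\varepsilon(y)}p_t^0(\Psi(x),\cdot)\,d\mu_0 .
\]
The two domains of integration have the same positive measure. Apply the upper bound in \eqref{eq:aronson} on the left and the lower bound on the right, and let $t\to0$. We obtain
\[
\dist\big(x,\Psi^{-1}(B_\varepsilon(y))\big)\leq C\big(|y-\Psi(x)|+\varepsilon\big).
\]
Letting $\varepsilon\to0$, we find a point $x'$ such that
\begin{equation}\label{eq:colip}
\Psi(x')=y,\qquad|x-x'|\leq C|y-\Psi(x)| .
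\end{equation}
In particular $\Psi$ is open and surjective.

If a fiber $\Psi^{-1}(y)$ contains $k$ distinct points, then for small $\varepsilon$ the set $\Psi^{-1}(B_{C\varepsilon}(y))$ contains $k$ disjoint balls of radius $\varepsilon$, because $\Psi$ is Lipschitz. Its measure is $\mu_0(B_{C\varepsilon}(y))=O(\varepsilon^n)$, so $k$ is bounded.

\emph{Step 4. $\Psi$ is bi-Lipschitz.} The map $\Psi$ is the identity outside a compact set, so it has degree one. By Proposition \ref{prop:vaisala}, its local index is positive everywhere. The indices of the points of a fiber add up to the degree, so each fiber is a single point. By \eqref{eq:colip} the inverse is Lipschitz. Now $\Psi_*m=\mu_0$ means that $\rho=\Psi^*\rho_0$, and \eqref{eq:metric} gives $\gamma=\Psi^*\gamma_0$.

\emph{Step 5. The isotropic case.} By \eqref{eq:metric}, $D\Psi$ is a multiple of an orthogonal matrix a.e.\ in $\Omega$, and it equals $I$ in $\Omega_e$. In the Frobenius norm we therefore have $|D\Psi|^n=n^{n/2}|\det D\Psi|$. Let $B$ be a ball containing $\overline\Omega$. Since $\Psi$ is a bijection of $B$, the mean of $|D\Psi|^n$ over $B$ is $n^{n/2}=|I|^n$. The mean of $D\Psi$ over $B$ is $I$. Strict convexity of $|\cdot|^n$ forces $D\Psi=I$ a.e.
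\end{proof}

\subsection{Proofs of Theorems \ref{thm:nonlocal} and \ref{thm:local}}

\begin{proof}[Proof of Theorem \ref{thm:local}]
If the DN maps agree, Lemma \ref{lem:glue} and Proposition \ref{prop:bilip} give all the conclusions. Conversely, let $J=0$ and $(\rho,\gamma)=(\Psi^*\rho_0,\Psi^*\gamma_0)$. Composition with $\Psi$ identifies the two weak formulations of \eqref{eq:local} and preserves boundary values. Hence the DN maps agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlocal}]
For a.e.\ $t$ the medium $(1,\gamma_2(\cdot,t))$ is admissible, with $D$ a large Euclidean ball. By Lemma \ref{lem:freeze}, the medium $(1,\gamma_1(\cdot,t))$ satisfies the assumptions of Proposition \ref{prop:bilip} with $J=0$. This provides the map $\Psi_t$. It preserves volume because both heat capacities equal $1$. In the isotropic case it is the identity, and Fubini's theorem gives $\gamma_1=\gamma_2$ a.e.\ in $\R^n_T$.
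\end{proof}

\appendix
\section{Discussion of nonlocal reference media}\label{sec:app}

Theorem \ref{thm:markov} allows the unknown medium to be nonlocal, but its proof uses finite speed of propagation for $L_0$. The fractional Laplacian is not rigid in the same sense, even among uniformly elliptic kernels. This also shows that a uniqueness theorem like that of \cite{LRZ22} needs a structural assumption on the kernel.

Let $\phi_1,\phi_2\in C_c^\infty(\Omega)$ be orthonormal, with disjoint supports and zero mean. Let $R$ be the rotation by a small angle $\theta\neq0$ in their span, extended by the identity on its orthogonal complement. Put $L=R(-\Delta)^sR^{-1}$.

The kernel $k(x,y)$ of $L-(-\Delta)^s$ is symmetric. It is a linear combination, with coefficients $O(\theta)$, of the functions $\phi_i(x)\phi_j(y)$ and $\phi_i(x)(-\Delta)^s\phi_j(y)$ and their transposes. Since $(-\Delta)^s\phi_j$ has zero mean and is $O((1+|y|)^{-n-2s})$, we have
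\[
\int k(x,y)\,dy=0,\qquad|k(x,y)|\leq C|\theta|\,|x-y|^{-n-2s}.
\]
Let $C_{n,s}|x-y|^{-n-2s}$ be the jump kernel of $(-\Delta)^s$. Then $L$ is the operator with jump kernel $C_{n,s}|x-y|^{-n-2s}-k(x,y)$, which is uniformly elliptic for small $\theta$.

The operator $R$ fixes $L^2(\Omega_e)$ and does not change values in $\Omega_e$. Hence the semigroups of $L$ and $(-\Delta)^s$ have the same exterior data. As in Lemma \ref{lem:U}, the functions $e^{-t(-\Delta)^s}f$ with $f\in L^2(\Omega_e)$ span a dense subspace. So $R$ is the only bounded intertwining operator which fixes $L^2(\Omega_e)$.

Now let $f\geq0$ be supported in the support of $\phi_1$, with $\langle f,\phi_1\rangle\neq0$. On the support of $\phi_2$ the function $Rf$ is a nonzero multiple of $\phi_2$, and so it changes sign. Thus $R$ does not preserve positivity, and no map $\Psi$ as in Theorem \ref{thm:markov} exists.

\begin{thebibliography}{GKLU07}

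\bibitem[ABE12]{ABE12} W.~Arendt, M.~Biegert, and A.~F.~M. ter Elst. Diffusion determines the manifold. \emph{J. Reine Angew. Math.}, 667:1--25, 2012.

\bibitem[ALP05]{ALP05} K.~Astala, M.~Lassas, and L.~P\"aiv\"arinta. Calder\'on's inverse problem for anisotropic conductivity in the plane. \emph{Comm. Partial Differential Equations}, 30:207--224, 2005.

\bibitem[AP06]{AP06} K.~Astala and L.~P\"aiv\"arinta. Calder\'on's inverse conductivity problem in the plane. \emph{Ann. of Math.}, 163:265--299, 2006.

\bibitem[Are02]{Are02} W.~Arendt. Does diffusion determine the body? \emph{J. Reine Angew. Math.}, 550:97--123, 2002.

\bibitem[Aro67]{Aro67} D.~G. Aronson. Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.}, 73:890--896, 1967.

\bibitem[BK92]{BK92} M.~I. Belishev and Y.~V. Kurylev. To the reconstruction of a Riemannian manifold via its spectral data (BC-method). \emph{Comm. Partial Differential Equations}, 17:767--804, 1992.

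\bibitem[Cal06]{Cal06} A.~P. Calder\'on. On an inverse boundary value problem. \emph{Comput. Appl. Math.}, 25:133--138, 2006. Reprint of the 1980 original.

\bibitem[CGRU23]{CGRU23} G.~Covi, T.~Ghosh, A.~R\"uland, and G.~Uhlmann. A reduction of the fractional Calder\'on problem to the local Calder\'on problem by means of the Caffarelli--Silvestre extension. arXiv preprint, 2023.

\bibitem[CK01]{CK01} B.~Canuto and O.~Kavian. Determining coefficients in a class of heat equations via boundary measurements. \emph{SIAM J. Math. Anal.}, 32:963--986, 2001.

\bibitem[CR16]{CR16} P.~Caro and K.~M. Rogers. Global uniqueness for the Calder\'on problem with Lipschitz conductivities. \emph{Forum Math. Pi}, 4:e2, 2016.

\bibitem[Dav92]{Dav92} E.~B. Davies. Heat kernel bounds, conservation of probability and the Feller property. \emph{J. Anal. Math.}, 58:99--119, 1992.

\bibitem[DL92]{DL92} R.~Dautray and J.-L. Lions. \emph{Mathematical analysis and numerical methods for science and technology}, Vol.~5. Springer, 1992.

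\bibitem[Fei22]{Fei22} A.~Feizmohammadi. An inverse boundary value problem for isotropic nonautonomous heat flows. arXiv:2203.13742, 2022.

\bibitem[FGK$^+$25]{FGK+25} A.~Feizmohammadi, T.~Ghosh, K.~Krupchyk, A.~R\"uland, J.~Sj\"ostrand, and G.~Uhlmann. Fractional anisotropic Calder\'on problem with external data. arXiv preprint, 2025.

\bibitem[FGKU21]{FGKU21} A.~Feizmohammadi, T.~Ghosh, K.~Krupchyk, and G.~Uhlmann. Fractional anisotropic Calder\'on problem on closed Riemannian manifolds. arXiv:2112.03480, 2021.

\bibitem[GKLU07]{GKLU07} A.~Greenleaf, Y.~Kurylev, M.~Lassas, and G.~Uhlmann. Full-wave invisibility of active devices at all frequencies. \emph{Comm. Math. Phys.}, 275:749--789, 2007.

\bibitem[GLU03]{GLU03} A.~Greenleaf, M.~Lassas, and G.~Uhlmann. On nonuniqueness for Calder\'on's inverse problem. \emph{Math. Res. Lett.}, 10:685--693, 2003.

\bibitem[GSU20]{GSU20} T.~Ghosh, M.~Salo, and G.~Uhlmann. The Calder\'on problem for the fractional Schr\"odinger equation. \emph{Anal. PDE}, 13:455--475, 2020.

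\bibitem[GU21]{GU21} T.~Ghosh and G.~Uhlmann. The Calder\'on problem for nonlocal operators. arXiv:2110.09265, 2021.

\bibitem[HL26]{HL26} S.~Honda and J.~Lu. Gel'fand's inverse problem under Ricci curvature bounds. arXiv:2602.14527, 2026.

\bibitem[HLOS18]{HLOS18} T.~Helin, M.~Lassas, L.~Oksanen, and T.~Saksala. Correlation based passive imaging with a white noise source. \emph{J. Math. Pures Appl.}, 116:132--160, 2018.

\bibitem[KKL01]{KKL01} A.~Katchalov, Y.~Kurylev, and M.~Lassas. \emph{Inverse boundary spectral problems}. Chapman \& Hall/CRC, 2001.

\bibitem[Kli78]{Kli78} W.~Klingenberg. \emph{Lectures on closed geodesics}. Springer, 1978.

\bibitem[Lam58]{Lam58} J.~Lamperti. On the isometries of certain function-spaces. \emph{Pacific J. Math.}, 8:459--466, 1958.

\bibitem[LRZ22]{LRZ22} Y.-H. Lin, J.~Railo, and P.~Zimmermann. The Calder\'on problem for a nonlocal diffusion equation with time-dependent coefficients. arXiv preprint, November 2022.

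\bibitem[Mil74]{Mil74} K.~Miller. Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. \emph{Arch. Rational Mech. Anal.}, 54:105--117, 1974.

\bibitem[Nor97]{Nor97} J.~R. Norris. Heat kernel asymptotics and the distance function in Lipschitz Riemannian manifolds. \emph{Acta Math.}, 179:79--103, 1997.

\bibitem[OAI26a]{OAI26a} OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch. Preprint, github.com/openai/math, 2026.

\bibitem[OAI26b]{OAI26b} OpenAI. Nonuniqueness for bounded measurable scalar conductivities in three dimensions. Preprint, github.com/openai/math, 2026.

\bibitem[Ric93]{Ric93} S.~Rickman. \emph{Quasiregular mappings}. Springer, 1993.

\bibitem[SC92]{SC92} L.~Saloff-Coste. Uniformly elliptic operators on Riemannian manifolds. \emph{J. Differential Geom.}, 36:417--450, 1992.

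\bibitem[SU87]{SU87} J.~Sylvester and G.~Uhlmann. A global uniqueness theorem for an inverse boundary value problem. \emph{Ann. of Math.}, 125:153--169, 1987.

\bibitem[Tat95]{Tat95} D.~Tataru. Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem. \emph{Comm. Partial Differential Equations}, 20:855--884, 1995.

\bibitem[Tit26]{Tit26} E.~C. Titchmarsh. The zeros of certain integral functions. \emph{Proc. London Math. Soc.}, 25:283--302, 1926.

\bibitem[UZ26]{UZ26} G.~Uhlmann and P.~Zimmermann. Fractional Calder\'on problem with $L^\infty$-conductivities. arXiv:2610.17524, 2026.

\bibitem[V\"ai66]{Vai66} J.~V\"ais\"al\"a. Discrete open mappings on manifolds. \emph{Ann. Acad. Sci. Fenn. Ser. A I}, 392, 1966.

\bibitem[Var67]{Var67} S.~R.~S. Varadhan. On the behavior of the fundamental solution of the heat equation with variable coefficients. \emph{Comm. Pure Appl. Math.}, 20:431--455, 1967.

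\bibitem[Yos80]{Yos80} K.~Yosida. \emph{Functional analysis}. Sixth edition, Springer, 1980.

\end{thebibliography}
\end{document}
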